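\documentclass[12pt, a4paper, leqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,times}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{example}[equation]{Example}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Rn}{\mathbb{R}^n}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\loc}{{\rm loc}}
\newcommand{\DG}{\mathrm{DG}}
\DeclareMathOperator*{\essinf}{ess\,inf}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\renewcommand{\phi}{\varphi}
\renewcommand{\rho}{\varrho}
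\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\ainc}[1]{{\normalfont(aInc)\ensuremath{_{#1}}}}
\newcommand{\adec}[1]{{\normalfont(aDec)\ensuremath{_{#1}}}}
\newcommand{\azero}{{\normalfont(A0)}}
\newcommand{\vaone}{{\normalfont(VA1-\ensuremath{n})}}

\begin{document}

\title[Continuity under anisotropic Orlicz growth]
{Continuity of minimizers of non-convex functionals with anisotropic Orlicz growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that bounded minimizers of $\int F(u,\nabla u)\,dx$ are continuous whenever the Borel function $F$ is comparable to an even convex function of the gradient with lower growth exponent greater than one. The growth may be arbitrarily fast and arbitrarily different in different directions, and $F$ need not be convex or continuous. For doubling growth we obtain H\"older continuity, also for $\omega$-minimizers of non-autonomous functionals. The proof replaces De Giorgi's shrinking lemma by an argument with infima of translates. It also gives a Liouville theorem in periodic media.
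\end{abstract}

\maketitle

\section{Introduction}

Regularity theory under generalized Orlicz growth has mostly been developed for growth functions which see only the length of the gradient. In this setting, Harjulehto, H\"ast\"o and Toivanen \cite{HarHT17} and Harjulehto, H\"ast\"o and Lee \cite{HarHL21} proved Harnack's inequality and H\"older continuity for quasiminimizers; the second paper also treats $\omega$-minimizers. As in the classical theorem of Giaquinta and Giusti \cite{GiaG82}, what matters is the size of the integrand, not its convexity or smoothness. In this paper we prove continuity results of this nature when the growth depends on the whole gradient vector, with no restriction on the anisotropy.

Anisotropic growth is well established in existence theory \cite{ChlGSW21}. The standard model is
\begin{equation}\label{eq:model}
F(x,u,\xi)\approx \sum_{i=1}^n|\xi_i|^{p_i},\qquad 1<p_i<\infty .
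\end{equation}
Giaquinta \cite{Gia87} and Marcellini \cite{Mar91} showed that minimizers may be unbounded if the exponents are far apart. Conditions for local boundedness were found by Fusco and Sbordone \cite{FusS90} and, for general convex growth functions, by Cianchi \cite{Cia00}. This leaves the question whether \emph{bounded} minimizers are continuous.

One group of results differentiates the Euler--Lagrange equation. For smooth convex integrands this gives Lipschitz continuity if the growth rates are close enough, see e.g.\ \cite{BelS20, Cho92, ElePT26, Mar91}. No such gap condition is needed for certain integrands which split into a sum. In particular, Bousquet, Brasco and Leone \cite{BouB20, BouBL24} proved Lipschitz continuity of bounded minimizers of $\sum_i\int|\partial_iu|^{p_i}$ when all $p_i\ge 2$ or all $p_i\le 2$; see also \cite{BilFZ07} and the recent paper of Lee, Ok and Stroffolini \cite{LeeOS26}. A second group of results follows De Giorgi \cite{DeG57} and allows rough coefficients. Here the exponents in \eqref{eq:model} must be very close to each other \cite{DiBGV16}, or the equation must have a special form \cite{LiaSV20, LisS09}, or the solution must satisfy an additional hypothesis \cite{Adi21}. The obstacle is De Giorgi's shrinking lemma, as explained in \cite{AmbCC26}. We have not found in the literature a continuity theorem for unrestricted anisotropy which applies to non-convex integrands, or to integrands that are only measurable in $u$.

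We consider the functional
\[
\cF(u,A):=\int_A F(x,u,\nabla u)\,dx,
\]
where $F:\Omega\times\R\times\Rn\to[0,\infty)$ is a Borel function with
\begin{equation}\label{eq:growth}
\Phi(x,\xi/L)-\Lambda\le F(x,t,\xi)\le \Phi(x,\xi)+\Lambda
\end{equation}
for some $L\ge1$ and $\Lambda\ge0$. The function $\Phi(x,\cdot)$ is finite, even and convex, and vanishes only at the origin. The conditions in the following theorems are defined in Section~\ref{sect:phi}. Briefly, \ainc{p} and \adec{q}, with $1<p\le q<\infty$, bound the growth of $\Phi$ along each ray from below and from above. They do not compare different directions.

\begin{thm}\label{thm:main}
Suppose that $F$ and $\Phi$ do not depend on $x$ and that $\Phi$ satisfies \ainc{p}. Then every locally bounded minimizer of $\cF$ is continuous. If $\Phi$ also satisfies \adec{q}, then it is locally H\"older continuous, with exponent depending only on $n$, $p$, $q$ and $L$.

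Moreover, there exists $Q_0=Q_0(n,p,L)>1$ such that both claims hold for locally bounded $Q_0$-quasiminimizers, and hence for locally bounded $\omega$-minimizers.
\end{thm}

The first claim needs no upper bound on the growth of $\Phi$. For instance, let $a_i$, $a$ and $b$ be Borel functions with values between two positive constants. Then we obtain H\"older continuity and continuity, respectively, for
\[
\sum_{i=1}^n a_i(u,\nabla u)\,|\partial_iu|^{p_i}
\qquad\text{and}\qquad
a(u,\nabla u)\,|\nabla u|^p+e^{b(u)(\partial_nu)^2},
\]
whatever the exponents $p_i,p>1$. The boundedness of $u$, the condition \ainc{p} and the finiteness of $\Phi$ cannot be omitted (Remark~\ref{rem:sharp}).

In the non-autonomous case we use a vanishing, anisotropic version \vaone{} of the condition (A1-$n$) of \cite{HarHL21}. It covers variable exponent and double phase variants of \eqref{eq:model} (Example~\ref{eg:va}).

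\begin{thm}\label{thm:nonaut}
Suppose that $\Phi$ satisfies \azero{}, \ainc{p} and \adec{q} and that $F$ satisfies \vaone{}. There exist $Q_1>1$ and $\alpha>0$, depending only on $n$, $p$, $q$ and $L$, such that every locally bounded $Q_1$-quasiminimizer of $\cF$ belongs to $C^{0,\alpha}_\loc(\Omega)$. In particular, this holds for locally bounded $\omega$-minimizers.
\end{thm}

For isotropic $\Phi$ this does not contain the results of \cite{HarHL21}, where the quasiminimizing constant is arbitrary, (A1-$n$) need not vanish, and $\omega$-minimality is required only on cubes (cf.\ Definition~\ref{def:min}). At large scales, continuity in $x$ can be replaced by periodicity:

\begin{thm}\label{thm:liouville}
Suppose that $\Omega=\Rn$, that $\Phi$ does not depend on $x$ and satisfies \ainc{p}, and that $F$ is $\Z^n$-periodic in $x$ and satisfies \eqref{eq:growth} with $\Lambda=0$. Then every bounded minimizer of $\cF$ is constant.
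\end{thm}

The three theorems follow from one oscillation estimate (Theorem~\ref{thm:decay}). The shrinking lemma compares many levels of $u$ in a fixed ball. Under anisotropic growth the natural shape of the ball changes with the level, so that in a fixed ball the Caccioppoli inequality may control only one directional derivative. We show that one direction at a time is enough. The key point is that the infimum of any family of translates of a minimizer satisfies the same Caccioppoli inequality as the minimizer (Section~\ref{sect:quasi}). Taking the infimum over a neighborhood of a subspace $V$ turns one minimum point into an open set of minimum points, and this set must be invariant in a new direction. We enlarge $V$ repeatedly and pass to limits of translates (Section~\ref{sect:prop}). If the oscillation did not decay, we would arrive at a function which attains both its infimum and its supremum at every point of a subspace and is Lipschitz in complementary directions. This is impossible (Section~\ref{sect:decay}). The argument uses compactness, so the constants are not explicit.

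Several ingredients have well-known relatives. Translates of minimizers are compared in the Hilbert--Haar theory, see e.g.\ \cite{Bou11}, and in Moser's work on periodic functionals \cite{Mos86}. Infima of translates are used to regularize viscosity supersolutions \cite{JenLS88}, and minima of quasisuperminimizers were studied in \cite{KinM03}. Our iteration is a form of intrinsic scaling \cite{DiB93}. In Section~\ref{sect:omega} we use Lipschitz truncation \cite{AceF84} at a level chosen by the pigeonhole principle, as in \cite{DieMS08}.

\section{Anisotropic \texorpdfstring{$\Phi$}{Phi}-functions}\label{sect:phi}

Throughout, $n\ge2$, $\Omega\subset\Rn$ is open and $B_r:=B_r(0)$. We write $\osc(u,A)$ for the essential oscillation of $u$ in $A$, and call $u$ continuous if it has a continuous representative. The letter $c$ stands for a positive constant which may change from line to line.

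\begin{defn}
An \emph{anisotropic $\Phi$-function} is an even convex function $\Phi:\Rn\to[0,\infty)$ which vanishes exactly at the origin. For $1<p\le q<\infty$, it satisfies
\begin{itemize}
\item[\ainc{p}] if $s^p\Phi(\xi)\le L\,\Phi(s\xi)$ for all $s\ge1$ and $\xi\in\Rn$;
\item[\adec{q}] if $\Phi(s\xi)\le Ls^q\,\Phi(\xi)$ for all $s\ge1$ and $\xi\in\Rn$.
\end{itemize}
If $\Phi$ depends on $x$, we assume that it is Borel and that these properties hold for $\Phi(x,\cdot)$, for every $x\in\Omega$, with the same constants. We denote $\Phi^+(x,s):=\max_{|\xi|\le s}\Phi(x,\xi)$ and say that
\begin{itemize}
\item[\azero{}] holds for $\Phi$ if $L^{-1}\le\Phi(x,\xi)\le L$ for all $x\in\Omega$ and $|\xi|=1$;
\item[\vaone{}] holds for $F$ if for every $\epsilon\in(0,1)$ there exist $r_\epsilon,\Lambda_\epsilon>0$ such that
\[
|F(x,t,\xi)-F(y,t,\xi)|\le\epsilon\,\Phi(y,\xi)+\Lambda_\epsilon
\]
whenever $t\in\R$, $0<|x-y|\le r_\epsilon$ and $\Phi(y,\xi)\le\Phi^+\big(y,\frac1{\epsilon|x-y|}\big)$.
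\end{itemize}
\end{defn}

The last condition is modeled on the vanishing conditions of H\"ast\"o and Ok \cite{HasO23}. We use the same $L$ in all the conditions and in \eqref{eq:growth}. By convexity, a bound $K^{-1}\Phi-\Lambda\le F\le K\Phi+\Lambda$ implies \eqref{eq:growth} for $K\Phi$ with $L\ge K^2$.

\begin{example}\label{eg:va}
Let $F=\sum_i a_i(x,t,\xi)|\xi_i|^{p_i(x)}$ with $1<p\le p_i\le q$. Suppose that the $a_i$ lie between positive constants and are uniformly continuous in $x$, uniformly in $(t,\xi)$, and that $|p_i(x)-p_i(y)|\log\frac1{|x-y|}\to0$ uniformly as $|x-y|\to0$. Then \vaone{} holds, since $|\xi_i|\le c(\epsilon|x-y|)^{-q}$ in the relevant range. It also holds for $F=\Phi=|\xi|^p+a(x)|\xi_n|^q$ with $0\le a\in C^{0,\beta}$ and $p\le q<p+\beta$, since then $|\xi_n|\le(\epsilon|x-y|)^{-1}$ in the relevant range.
\end{example}

For an anisotropic $\Phi$-function and $E>0$, let $|\cdot|_E$ be the norm with unit ball $\{\Phi\le E\}$. The natural neighborhoods in the $x$-variable are the polar bodies
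\[
D_E:=\{x\in\Rn : x\cdot\xi\le|\xi|_E\text{ for all }\xi\in\Rn\}.
\]

\begin{lem}\label{lem:gauge}
Let $\Phi$ satisfy \ainc{p} and let $0<E\le E'$.
\begin{enumerate}
\item[(a)] We have $|\xi|_{E'}\le|\xi|_E\le\min\{E'/E,(LE'/E)^{1/p}\}\,|\xi|_{E'}$. If \adec{q} holds, then $|\xi|_{E'}\le(LE/E')^{1/q}|\xi|_E$.
\item[(b)] If $|\xi|_E\ge1$, then $E|\xi|_E\le\Phi(\xi)$ and $E|\xi|_E^p\le L\Phi(\xi)$.
\item[(c)] Any given ball $B_r$ contains $D_E$ for large $E$ and is contained in $D_E$ for small $E$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $\xi\ne0$ and $\eta:=\xi/|\xi|_E$, so that $\Phi(\eta)=E$. Apply convexity, \ainc{p} and \adec{q} to $\Phi(s\eta)$, with $s=|\xi|_E/|\xi|_{E'}$ for (a) and $s=|\xi|_E$ for (b). The set $\{\Phi\le E\}$ contains a given ball for large $E$, because $\Phi$ is finite. It is contained in a given ball centered at the origin for small $E$, because $\Phi$ vanishes only there. Taking polars gives (c).
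\end{proof}

Without \adec{q}, limits of rescaled $\Phi$-functions may be infinite or vanish on open sets. We therefore pass to limits in the norms instead.

\begin{defn}
A \emph{scale} is a sequence $(\|\cdot\|_k)_{k\in\Z}$ of norms on $\Rn$ such that
\[
\|\eta\|_{k+1}\le\|\eta\|_k\le2\|\eta\|_{k+1}
\quad\text{and}\quad
\tfrac1{\sqrt n}|\eta|\le\|\eta\|_0\le|\eta| .
\]
An anisotropic $\Phi$-function $\Psi$ \emph{generates} the scale if $\{\Psi\le2^k\}$ is the unit ball of $\|\cdot\|_k$ for every $k$.
\end{defn}

By the Arzel\`a--Ascoli theorem, every sequence of scales has a subsequence which converges to a scale, in the sense that each norm converges uniformly on the unit sphere.

John's theorem \cite{Joh48} says that for every norm $\|\cdot\|$ on $\Rn$ there is an invertible matrix $A$ with $|\eta|/\sqrt n\le\|A\eta\|\le|\eta|$. Apply it to $|\cdot|_E$ and set $T:=A^{-\top}$. Then
\begin{equation}\label{eq:john}
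\Psi(\eta):=\frac{\Phi(T^{-\top}\eta)}{E}\ \text{ generates a scale, and }\ D_E\subset T\overline{B_1}\subset\sqrt n\,D_E .
\end{equation}
The function $\Psi$ inherits \ainc{p} and \adec{q} from $\Phi$ with the same constants.

\section{Quasiminimizers}\label{sect:quasi}

\begin{defn}\label{def:min}
Let $u\in W^{1,1}_\loc(\Omega)$ and $F(\cdot,u,\nabla u)\in L^1_\loc(\Omega)$. We call $u$
\begin{itemize}
\item[(i)] a \emph{$Q$-quasiminimizer} of $\cF$, where $Q\ge1$, if
\[
\cF(u,\{u\ne v\})\le Q\,\cF(v,\{u\ne v\})
\]
for every $v\in W^{1,1}_\loc(\Omega)$ such that $u-v$ has compact support in $\Omega$;
\item[(ii)] a \emph{minimizer} if it is a $1$-quasiminimizer;
\item[(iii)] an \emph{$\omega$-minimizer} if it is a $(1+\omega(r))$-quasiminimizer in every ball of radius $r$ in $\Omega$, where $\omega(r)\to0$ as $r\to0$.
\end{itemize}
\end{defn}

Since our regularity claims are local, those on $\omega$-minimizers follow from those on quasiminimizers.

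We next isolate the properties of quasiminimizers that we need. Fix $p>1$, $C_0\ge1$ and a scale. We say that $\phi:\Rn\to[0,\infty)$ is \emph{$k$-admissible} if it is Lipschitz, has compact support and satisfies $\|\nabla\phi\|_k\le1$ a.e. Note that the cones $(s-|x-z|)_+$ are $0$-admissible. We write $w_h:=w(\cdot+h)$.

\begin{defn}\label{def:DG}
Let $N\in\N\cup\{\infty\}$. A function $u\in W^{1,1}_\loc(B_{2N})$ with $0\le u\le1$ belongs to $\DG_N$ if the following hold for both $w=u$ and $w=1-u$, for all integers $-N\le k\le l\le N$, and for all $k$-admissible $\phi$ with support in $B_N$. First,
\begin{equation}\label{eq:C1}
\int\|\nabla(\phi-w)_+\|_k\,dx\le C_0\,|\{w<\phi\}| .
\end{equation}
Second, for all $h_1,\dots,h_m\in B_N$, $m\le N$, there exists $\psi\in W^{1,1}(\Rn)$ with $0\le\psi\le\phi$ such that
\[
\int_{B_N}\big|\psi-\min\{\phi,w_{h_1},\dots,w_{h_m}\}\big|\,dx\le\frac1N
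\]
and
\begin{equation}\label{eq:C2}
\int\big(\|\nabla\psi\|_l-C_0\big)_+^p\,dx\le C_0\,2^{k-l}\,|\{\phi>0\}| .
\end{equation}
\end{defn}

For $N=\infty$ this means that $u$ is defined in $\Rn$ and that \eqref{eq:C2} holds for $\psi=\min\{\phi,w_{h_1},\dots,w_{h_m}\}$ itself, for every finite set of translations. The class $\DG_\infty$ is invariant under translations and under $u\mapsto1-u$.

\begin{lem}[Caccioppoli inequality for translates]\label{lem:cacc}
Let $N\in\N$, and let $\Psi$ satisfy \ainc{p} and generate a scale. Let $G\ge0$ be a Borel function with
\[
\Psi(\eta/L)-2^{-N}\le G(x,t,\eta)\le\Psi(\eta)+2^{-N},
\]
and let $u$ be a $Q$-quasiminimizer of $\int G(x,u,\nabla u)\,dx$ in $B_{2N}$, with $0\le u\le1$ and $Q^N\le2$. Then $u\in\DG_N$ with $C_0=7L^{p+1}$ in each of the following cases:
\begin{enumerate}
\item $G$ does not depend on $x$;
\item the assumptions hold in all of $\Rn$, and every ball of radius $\delta$ contains a period of $x\mapsto G(x,\cdot,\cdot)$, where $\delta=\delta(n,p,L,N)\in(0,1)$ is small enough.
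\end{enumerate}
\end{lem}

\begin{proof}
Since $\Psi$ is even, $1-u$ is a quasiminimizer for the integrand $G(x,1-t,-\eta)$, which satisfies the same assumptions. So it suffices to consider $w=u$. Fix $k\le l$ and $\phi$, and denote $U:=\{\phi>0\}$. We have $G(x,\phi,\nabla\phi)\le2^{k+1}$ a.e. Comparing $w$ with $\max\{w,\phi\}$, we find that
\[
\int_{\{w<\phi\}}\Psi(\nabla w/L)\,dx\le5\cdot2^k\,|\{w<\phi\}| .
\]
By Lemma~\ref{lem:gauge}(b), $\|\eta\|_k\le L+L2^{-k}\Psi(\eta/L)$. Thus \eqref{eq:C1} holds with constant $1+6L$.

Let $\cE(\psi):=\int_UG(x,\psi,\nabla\psi)\,dx$ for $\psi\in W^{1,1}(\Rn)$ with $0\le\psi\le\phi$. Let $h\in B_N$ in case (1), and let $h$ be a period in case (2). Then $w_h$ is a quasiminimizer of the same functional in $B_N$. Comparison with $\max\{w_h,\psi\}$ gives
\[
\int_{\{w_h<\psi\}}G(x,w_h,\nabla w_h)\,dx\le Q\int_{\{w_h<\psi\}}G(x,\psi,\nabla\psi)\,dx .
\]
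We add the integral of $G(x,\psi,\nabla\psi)$ over $U\cap\{w_h\ge\psi\}$ to both sides and obtain
\begin{equation}\label{eq:lattice}
\cE(\min\{\psi,w_h\})\le Q\,\cE(\psi).
\end{equation}
Applying this $m$ times, we see that $\psi:=\min\{\phi,w_{h_1},\dots,w_{h_m}\}$ satisfies $\cE(\psi)\le2\cE(\phi)$. Hence $\int\Psi(\nabla\psi/L)\,dx\le5\cdot2^k|U|$. By Lemma~\ref{lem:gauge}(b), $(\|\eta\|_l-L)_+^p\le L^{p+1}2^{-l}\Psi(\eta/L)$, and \eqref{eq:C2} follows. This proves case (1).

In case (2), we replace each $h_i\in B_N$ by a period $h_i'$ with $|h_i-h_i'|\le\delta$. This changes the minimum in $L^1(B_N)$ by at most $N\delta\int_{B_{2N+1}}|\nabla w|\,dx$. The proof of \eqref{eq:C1} now applies also to the cone $(2N+2-|x|)_+$ and bounds the last integral in terms of $n$, $L$ and $N$. So the change is at most $\frac1N$ if $\delta$ is small.
\end{proof}

\section{Estimating the essential infimum}\label{sect:essinf}

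In Sections~\ref{sect:essinf}--\ref{sect:decay} we use only Definition~\ref{def:DG}, with fixed $p$ and $C_0$. We start with a version of De Giorgi's critical density lemma. Testing with cones of fixed slope avoids any need for doubling.

\begin{lem}\label{lem:density}
Let $u\in\DG_N$, $\overline{B_1(z)}\subset B_N$ and $0<2r<s\le1$. If $\essinf_{B_r(z)}u\le r$, then
\[
|\{u<s\}\cap B_s(z)|\ge c_0(s-2r)^n,
\]
where $c_0>0$ depends only on $n$ and $C_0$.
\end{lem}

\begin{proof}
For $t\in(0,1]$ let $\phi_t:=(t-|x-z|)_+$, $a(t):=|\{u<\phi_t\}|$ and $I(t):=\int(\phi_t-u)_+\,dx$. Then $I(t)=\int_0^ta$, and $I(t)>0$ for $t>2r$. By H\"older's inequality, the Sobolev inequality in $W^{1,1}$ and \eqref{eq:C1} with $k=0$,
\[
I(t)\le c\,a(t)^{\frac1n}\int|\nabla(\phi_t-u)_+|\,dx\le c\,a(t)^{\frac{n+1}n}.
\]
Hence $(I^{1/(n+1)})'\ge c$ a.e.\ in $(2r,1)$, so that $I(s)\ge c(s-2r)^{n+1}$. Using the displayed inequality once more, we get $a(s)\ge c_0(s-2r)^n$. Finally, $\{u<\phi_s\}\subset\{u<s\}\cap B_s(z)$.
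\end{proof}

For $u\in\DG_\infty$ we define the closed set
\[
Z(u):=\Big\{z\in\Rn:\essinf_{B_r(z)}u=0\text{ for every }r>0\Big\}.
\]
Thus $Z(u)$ and $Z(1-u)$ are the sets where $u$ attains the values $0$ and $1$. We do not yet know that they are disjoint. By Lemma~\ref{lem:density},
\begin{equation}\label{eq:dens0}
|\{u<s\}\cap B_s(z)|\ge c_0s^n\qquad\text{for }z\in Z(u)\text{ and }0<s\le1 .
\end{equation}

\begin{lem}[Compactness]\label{lem:compact}
Let $u_j\in\DG_{N_j}$ with respect to scales $(\|\cdot\|^{(j)}_k)_k$, where $N_j\to\infty$ (the value $N_j=\infty$ is allowed). Along a subsequence, the scales converge, $u_j\to u$ in $L^1_\loc(\Rn)$, and $u\in\DG_\infty$ with respect to the limit scale.

Furthermore, if $\essinf_{B_{r_j}(z)}u_j\le r_j$ and $r_j\to0^+$, then $z\in Z(u)$. The same holds for $1-u_j$ and $1-u$.
\end{lem}

\begin{proof}
The cone $(R+1-|x|)_+$ exceeds $1$ in $B_R$. Using it in \eqref{eq:C1}, we see that $u_j$ is bounded in $W^{1,1}(B_R)$ for large $j$. So we may assume that the scales converge and that $u_j\to u$ in $L^1_\loc$ and a.e. Let $(w_j,w)$ be $(u_j,u)$ or $(1-u_j,1-u)$.

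Let $\phi$ be $k$-admissible for the limit scale and let $\theta\in(0,1)$. For large $j$, the function $\phi^\theta:=(\theta\phi-(1-\theta))_+$ is $k$-admissible for the $j$th scale, and $\|\cdot\|_l^{(j)}\ge\theta\|\cdot\|_l$. Given $h_1,\dots,h_m$, let $\psi_j$ be the function from Definition~\ref{def:DG} for $w_j$ and $\phi^\theta$. Then $\psi_j\to\psi^\theta:=\min\{\phi^\theta,w_{h_1},\dots,w_{h_m}\}$ in $L^1$, and $\nabla\psi_j$ is bounded in $L^p$ by \eqref{eq:C2}. By weak lower semicontinuity,
\[
\int(\theta\|\nabla\psi^\theta\|_l-C_0)_+^p\,dx\le C_02^{k-l}|\{\phi>0\}| .
\]
We let $\theta\to1$ and use lower semicontinuity again to obtain \eqref{eq:C2} for $w$. In particular, $u\in W^{1,p}_\loc(\Rn)$.

If $w_j(x)\to w(x)$ and $w_j(x)<\phi^\theta(x)$ for infinitely many $j$, then $w(x)\le\phi^\theta(x)<\phi(x)$. Hence $\limsup_j|\{w_j<\phi^\theta\}|\le|\{w<\phi\}|$. Since $\int\|\nabla f\|_k\,dx$ is lower semicontinuous under $L^1$-convergence of $f$, we get \eqref{eq:C1} for $w$ by letting $j\to\infty$ and then $\theta\to1$.

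For the last claim, Lemma~\ref{lem:density} and Fatou's lemma give $|\{u\le s\}\cap B_s(z)|\ge c_0s^n$ for all $s\in(0,1]$. Thus $z\in Z(u)$.
\end{proof}

\section{Propagation of extrema}\label{sect:prop}

In this section the scale is fixed. For $u\in\DG_\infty$ and a linear subspace $V\subset\Rn$, let $H_V(u)$ be the closure of $\{u_h:h\in V\}$ in $L^1_\loc(\Rn)$. It is a compact subset of $\DG_\infty$ by Lemma~\ref{lem:compact}. If $u'\in H_V(u)$, then $H_V(u')\subset H_V(u)$, and by the last claim of that lemma
\begin{equation}\label{eq:persist}
z+V\subset Z(u)\ \Longrightarrow\ z+V\subset Z(u').
\end{equation}
We define the subspace of \emph{flat directions} of the scale by
\[
W:=\Big\{\eta\in\Rn:\sup_{k\in\Z}\|\eta\|_k<\infty\Big\}.
\]
It is trivial for scales generated by a $\Phi$-function. It can be non-trivial for limits of such scales when \adec{q} is not assumed.

The next lemma is our substitute for the shrinking lemma.

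\begin{lem}\label{lem:hopf}
Let $V$ be a subspace with $V^\perp\not\subset W$. There is a unit vector $e\in V^\perp$ with the following property: for all $u\in\DG_\infty$, $z\in Z(u)$ and $t\in\R$, there exists $u'\in H_V(u)$ with $z+te\in Z(u')$.
\end{lem}

\begin{proof}
Let $m_k$ be the maximum of $\|\cdot\|_k$ on the Euclidean unit sphere of $V^\perp$, attained at $e_k$. By assumption, $m_k\to\infty$ as $k\to-\infty$. There is a linear functional on $V^\perp$ which is dominated by $\|\cdot\|_k$ and equals $m_k$ at $e_k$. Its Euclidean norm is at most $m_k$, so it is $\eta\mapsto m_ke_k\cdot\eta$. Thus
\begin{equation}\label{eq:direction}
m_k|e_k\cdot\eta|\le\|\eta\|_k\le m_k|\eta|\qquad\text{for }\eta\in V^\perp .
\end{equation}
We fix a sequence $k\to-\infty$ along which $e_k$ converges, and call the limit $e$.

Let $u\in\DG_\infty$ and $\rho>0$, and define
\[
v(x):=\essinf_{V+B_\rho(x)}u .
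\]
This function is invariant under translations in $V$. If $\{h_i\}$ is a countable dense subset of $V+B_\rho$, then $v=\inf_iu_{h_i}$ a.e. Indeed, $v(x)\le u(x+h_i)$ whenever $x+h_i$ is a Lebesgue point. Conversely, by the continuity of translations in $L^1_\loc$, we have $\inf_iu_{h_i}\le u_h$ a.e.\ for every $h\in V+B_\rho$, and so $\inf_iu_{h_i}\le v$ a.e.\ by Fubini's theorem. We apply \eqref{eq:C2} with $l=k$ to $h_1,\dots,h_m$ and let $m\to\infty$. It follows that $v\in W^{1,p}_\loc(\Rn)$ and
\begin{equation}\label{eq:vcacc}
\int\|\nabla\min\{\phi,v\}\|_k^p\,dx\le c\,|\{\phi>0\}|
\end{equation}
for every $k$-admissible $\phi$, with $c=c(p,C_0)$.

Write $x=x'+y$ with $x'\in V$ and $y\in V^\perp$. Fix $R>0$, set $\epsilon_k:=R/(2m_k)$ and
\[
\phi(x):=\epsilon_k\Big(3-\frac{|y|}R-\frac{|x'|}\tau\Big)_+ .
\]
By \eqref{eq:direction}, $\phi$ is $k$-admissible if $\tau$ is large enough, depending on $k$ and $R$. In the cylinder $S:=\{|y|<R,\ |x'|<\tau\}$ we have $\phi>\epsilon_k$, and $|\{\phi>0\}|\le3^n|S|$. Let $g_k:=\min\{v/\epsilon_k,1\}$. Since $\nabla v\in V^\perp$ a.e., \eqref{eq:direction} shows that
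\[
|e_k\cdot\nabla g_k|\le\tfrac2R\,\|\nabla\min\{\phi,v\}\|_k\qquad\text{a.e.\ in }S .
\]
As $g_k$ depends only on $y$, we conclude from \eqref{eq:vcacc} that the average of $|e_k\cdot\nabla g_k|^p$ over $\{y\in V^\perp:|y|<R\}$ is at most $cR^{-p}$. This bound does not depend on $k$ or $\tau$.

As $k\to-\infty$, $g_k$ converges boundedly to the characteristic function $\chi$ of $\{v>0\}$. Hence $e_k\cdot\nabla g_k\to\partial_e\chi$ in distributions. Since $p>1$ and $R$ is arbitrary, $\partial_e\chi\in L^p_\loc(\Rn)$. So $\chi$ is absolutely continuous on almost every line parallel to $e$. Because it takes only the values $0$ and $1$, it follows that $\chi(\cdot+te)=\chi$ a.e., for every $t\in\R$.

Now let $z\in Z(u)$. Then $v=0$ in $B_\rho(z)$, and therefore $v=0$ a.e.\ in $B_\rho(z+te)$. Thus the essential infimum of $u$ over $V+B_{2\rho}(z+te)$ is zero. This set is a countable union of balls $B_{2\rho}(z+te+h)$ with $h\in V$. So there exists $h(\rho)\in V$ with
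\[
\essinf_{B_{2\rho}(z+te)}u_{h(\rho)}\le2\rho .
\]
We let $\rho\to0$ and obtain $u'$ from Lemma~\ref{lem:compact}.
\end{proof}

Lemma~\ref{lem:hopf} produces one new zero, and only after a translation. Since the translation is in $V$, it does not destroy any zero set parallel to $V$. This allows us to collect zeros one at a time, for both $u$ and $1-u$.

\begin{prop}\label{prop:flag}
Suppose that $0\in Z(u)\cap Z(1-u)$ for some $u\in\DG_\infty$. Then there exist a subspace $V$ with $V^\perp\subset W$ and a function $u^*\in\DG_\infty$ with $V\subset Z(u^*)\cap Z(1-u^*)$.
\end{prop}

\begin{proof}
Call a subspace $V$ \emph{good} if
\begin{enumerate}
\item[(i)] for all $w\in\DG_\infty$ and $z\in Z(w)$ there is $w'\in H_V(w)$ with $z+V\subset Z(w')$; and
\item[(ii)] there is $u^*\in\DG_\infty$ with $V\subset Z(u^*)\cap Z(1-u^*)$.
\end{enumerate}
The subspace $\{0\}$ is good. Let $V$ be good and of maximal dimension, and suppose that $V^\perp\not\subset W$. Take $e$ from Lemma~\ref{lem:hopf} and set $V':=V+\R e$. We claim that
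\begin{equation}\label{eq:claim}
\text{for all $w\in\DG_\infty$ and $z\in Z(w)$ there is $w'\in H_V(w)$ with $z+V'\subset Z(w')$.}
\end{equation}

Let $t_0=0,t_1,t_2,\dots$ enumerate the rationals. We construct $w^i\in H_V(w)$ such that $z+t_je+V\subset Z(w^i)$ for $j\le i$. The function $w^0$ is given by (i). Suppose that $w^{i-1}$ has been found. Since $z\in Z(w^{i-1})$, Lemma~\ref{lem:hopf} gives $\tilde w\in H_V(w^{i-1})$ with $z+t_ie\in Z(\tilde w)$. By (i), there is $w^i\in H_V(\tilde w)\subset H_V(w^{i-1})$ with $z+t_ie+V\subset Z(w^i)$. The earlier planes lie in $Z(w^i)$ by \eqref{eq:persist}. Let $w'\in H_V(w)$ be a limit point of $(w^i)$. By Lemma~\ref{lem:compact}, $Z(w')$ contains all the planes $z+t_je+V$. It is closed, so \eqref{eq:claim} follows.

Since $H_V(w)\subset H_{V'}(w)$, \eqref{eq:claim} shows that $V'$ satisfies (i). Let $u^*$ be from (ii). By \eqref{eq:claim}, there is $u^1\in H_V(u^*)$ with $V'\subset Z(u^1)$, and $V\subset Z(1-u^1)$ by \eqref{eq:persist}. Applying \eqref{eq:claim} to $1-u^1$, we find $u^2\in H_V(u^1)$ with $V'\subset Z(1-u^2)$. As $V'$ is a union of planes parallel to $V$, \eqref{eq:persist} gives $V'\subset Z(u^2)$. Thus $V'$ is good, which contradicts the maximality of $V$.
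\end{proof}

\section{Oscillation decay}\label{sect:decay}

\begin{prop}\label{prop:nojump}
For every scale and every $u\in\DG_\infty$, we have $0\notin Z(u)\cap Z(1-u)$.
\end{prop}

\begin{proof}
Suppose that the claim fails. Among all the scales for which it fails, choose one with $\dim W$ maximal, and let $u$ be a corresponding function.

We first show that the scale can be chosen so that, in addition,
\begin{equation}\label{eq:stuck}
\|\eta\|_k=\|\eta\|_0\qquad\text{for all }\eta\in W\text{ and }k\in\Z .
\end{equation}
For $j\in\N$, John's theorem gives a matrix $A_j$ such that $\|\eta\|^{(j)}_k:=\|A_j\eta\|_{k-j}$ is a scale. Let $u_j(x):=u(A_j^{-\top}x)$. The inequalities \eqref{eq:C1} and \eqref{eq:C2} are invariant under this linear change of variables and shift of indices. So $u_j\in\DG_\infty$ with respect to the $j$th scale, and $0\in Z(u_j)\cap Z(1-u_j)$. By Lemma~\ref{lem:compact}, a subsequence of the scales converges to a scale $(\|\cdot\|'_k)$ for which the claim also fails. We may assume that the subspaces $A_j^{-1}W$ converge to a subspace $W'$ of the same dimension.

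On $W$, the norms $\|\cdot\|_{-j}$ increase to a norm as $j\to\infty$, and the convergence is uniform on the unit sphere. Hence, for fixed $k$, $\|\xi\|_{k-j}/\|\xi\|_{-j}\to1$ uniformly on $W\setminus\{0\}$. It follows that $\|\eta\|'_k=\|\eta\|'_0$ for all $\eta\in W'$ and all $k$. In particular, $W'$ consists of flat directions of the new scale. By the maximality of $\dim W$, there are no others. Thus the new scale satisfies \eqref{eq:stuck}, and we work with it from now on.

By Proposition~\ref{prop:flag}, we may assume that $V\subset Z(u)\cap Z(1-u)$, where $V^\perp\subset W$. Consider the seminorm $[\eta]:=\lim_{l\to\infty}\|\eta\|_l$. We use \eqref{eq:C2} with $k=0$, $m=1$, $h_1=0$ and $\phi=(R+1-|x|)_+$:
\[
\int_{B_R}\big([\nabla u]-C_0\big)_+^p\,dx\le C_02^{-l}|B_{R+1}|\qquad\text{for all }l\ge0 .
\]
Therefore $[\nabla u]\le C_0$ a.e.\ in $\Rn$.

Choose a Lebesgue point $x$ of $u$ whose orthogonal projection $y$ on $V^\perp$ satisfies $\sqrt n\,C_0|y|\le\frac14$. By \eqref{eq:stuck}, $|y\cdot\eta|\le\sqrt n\,|y|\,[\eta]$ for $\eta\in V^\perp$. The Hahn--Banach theorem gives $h\in y+V$ with $|h\cdot\eta|\le\sqrt n\,|y|\,[\eta]$ for all $\eta\in\Rn$. Then $|h\cdot\nabla u|\le\frac14$ a.e., and so $|u_h-u|\le\frac14$ a.e. The point $x-h$ lies in $V\subset Z(u)$. Thus \eqref{eq:dens0} yields
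\[
|\{u<s+\tfrac14\}\cap B_s(x)|\ge c_0s^n\qquad\text{for }0<s\le1 .
\]
Since $x$ is a Lebesgue point, $u(x)\le\frac14$. The same argument for $1-u$ gives $u(x)\ge\frac34$, a contradiction.
\end{proof}

\begin{thm}[Oscillation decay]\label{thm:decay}
There exists an integer $N=N(n,p,C_0)\ge2$ such that, for every scale and every $u\in\DG_N$,
\[
\osc(u,B_{1/N})\le1-\tfrac1N .
\]
\end{thm}

\begin{proof}
Otherwise, for every $N\ge2$ there are a scale and $u_N\in\DG_N$ such that both $u_N$ and $1-u_N$ have essential infimum less than $\frac1N$ in $B_{1/N}$. Lemma~\ref{lem:compact} then gives $u\in\DG_\infty$ with $0\in Z(u)\cap Z(1-u)$. This contradicts Proposition~\ref{prop:nojump}.
\end{proof}

\section{Continuity of minimizers}\label{sect:cont}

Given $N$ from Theorem~\ref{thm:decay}, we denote $\gamma:=1-\frac1N$ and $\kappa:=2N\sqrt n$. Suppose that $\lambda>0$ and $\mu\le u\le\mu+\lambda$ in $x_0+\kappa\lambda D_E\subset\Omega$. With $T$ from \eqref{eq:john}, we define
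\begin{equation}\label{eq:rescale}
\tilde u(x):=\frac{u(x_0+\lambda Tx)-\mu}\lambda,
\qquad
G(x,t,\eta):=\frac{F(x_0+\lambda Tx,\mu+\lambda t,T^{-\top}\eta)}E .
\end{equation}
Then $0\le\tilde u\le1$ in $B_{2N}$. If $u$ is a $Q$-quasiminimizer of $\cF$, then $\tilde u$ is a $Q$-quasiminimizer for the integrand $G$. Whenever $\tilde u\in\DG_N$, Theorem~\ref{thm:decay} and \eqref{eq:john} give the implication
\begin{equation}\label{eq:step}
\osc(u,x_0+\kappa\lambda D_E)\le\lambda
\quad\Longrightarrow\quad
\osc\big(u,x_0+\tfrac\lambda ND_E\big)\le\gamma\lambda .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $N$ correspond to $C_0=7L^{p+1}$ and set $Q_0:=2^{1/N}$. Let $u$ be a $Q_0$-quasiminimizer. The claims are local, so we may assume that $\osc(u,\Omega)\le\lambda_0$ for some $\lambda_0\in(0,\infty)$. If $E\ge2^N\Lambda$, then $G$ satisfies the assumptions of Lemma~\ref{lem:cacc}(1). So \eqref{eq:step} holds for all such $E$.

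Let $\Omega'\Subset\Omega$. By Lemma~\ref{lem:gauge}(c), we can choose $E_0>2^N\Lambda$ such that $x_0+\kappa\lambda_0D_{E_0}\subset\Omega$ for all $x_0\in\Omega'$, and then $E_{i+1}\ge E_i$ such that
\begin{equation}\label{eq:nested}
D_{E_{i+1}}\subset\tfrac1{\kappa N}D_{E_i} .
\end{equation}
It follows from \eqref{eq:step} by induction that
\begin{equation}\label{eq:iterate}
\osc\big(u,x_0+\kappa\gamma^i\lambda_0D_{E_i}\big)\le\gamma^i\lambda_0
\qquad\text{for all }i\ge0\text{ and }x_0\in\Omega' .
\end{equation}
The sets $\kappa\gamma^i\lambda_0D_{E_i}$ are neighborhoods of the origin which do not depend on $x_0$. Hence $u$ is continuous in $\Omega'$.

If \adec{q} holds, then by Lemma~\ref{lem:gauge}(a) we can take $E_i=M^iE_0$ in \eqref{eq:nested}, with $M:=L(\kappa N)^q$. The same lemma gives $D_{E_i}\supset M^{-i}D_{E_0}$. So \eqref{eq:iterate} bounds the oscillation in a ball of radius $c(\gamma/M)^i$ by $\gamma^i\lambda_0$. This is H\"older continuity with exponent $\alpha=\log\gamma/\log(\gamma/M)$.
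\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:liouville}]
Let $N$ be as in the previous proof and suppose that $\lambda:=\osc(u,\Rn)>0$. We use \eqref{eq:rescale} with $x_0=0$, $\mu=\essinf u$ and $E\to0$. By Lemma~\ref{lem:gauge}(c) and \eqref{eq:john}, $T^{-1}\to0$. So, for small $E$, the lattice $(\lambda T)^{-1}\Z^n$ of periods of $G$ meets every ball of radius $\delta$. Since $\Lambda=0$, Lemma~\ref{lem:cacc}(2) applies, and $\osc(u,\frac\lambda ND_E)\le\gamma\lambda$ by \eqref{eq:step}. These sets exhaust $\Rn$ as $E\to0$. Thus $\lambda\le\gamma\lambda$, a contradiction.
\end{proof}

\begin{remark}\label{rem:sharp}
Boundedness cannot be omitted from Theorem~\ref{thm:main}, by the examples in \cite{Gia87, Mar91}.

Nor can \ainc{p}. For $F=\sum_i|\xi_i|$, every Sobolev function which is non-decreasing in each variable is a minimizer, because $F(\xi)\ge\sum_i\xi_i$ with equality at its gradient. The bounded discontinuous function $(x_1+x_2)/(|x_1|+|x_2|)$ is of this kind.

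Finally, $\Phi$ must be finite. Let $n\ge3$, and let $F(\xi)=|\xi|^2$ for $|\xi_1|\le1$ and $F(\xi)=\infty$ otherwise. Consider $u=x_1+g(x_2,\dots,x_n)$, where $g\in W^{1,2}$ is bounded and discontinuous. If $v$ has finite energy and $v-u$ has compact support, then $\partial_1(v-u)\le0$, and so $v=u$. Thus $u$ is a minimizer.
\end{remark}

\section{Continuity of \texorpdfstring{$\omega$}{omega}-minimizers in the non-autonomous case}\label{sect:omega}

When $F$ depends on $x$, different translates minimize different functionals. By \vaone{}, these are close only on a bounded range of gradients, so \eqref{eq:lattice} cannot be iterated directly. We return to this range after each step by Lipschitz truncation.

We use the following form of that result. There is $c_n\ge1$ such that, for every norm $\|\cdot\|$ on $\Rn$ and every $f\in W^{1,1}(\Rn)$, there is a Lipschitz function $g$ with
\begin{equation}\label{eq:trunc}
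\|\nabla g\|\le c_n\ \text{ a.e.}\quad\text{and}\quad
|\{g\ne f\}|\le c_n\int_{\{\|\nabla f\|>1\}}\|\nabla f\|\,dx .
\end{equation}
For the Euclidean norm, see \cite{AceF84} or the proof in \cite[Section~6.6.3]{EvaG92}. The general case follows by John's theorem and a linear change of variables.

We denote $\nu:=L^{-q-1}$, so that $\Phi(x,\xi/L)\ge\nu\Phi(x,\xi)$ by \adec{q}.

\begin{lem}\label{lem:cacc2}
There exists $C_0=C_0(q,L)$, and for every $N\in\N$ there exists $\delta=\delta(n,p,q,L,N)\in(0,1)$, with the following property. Let $\Psi(x,\cdot)$, $x\in B_{2N}$, be anisotropic $\Phi$-functions such that $\Psi_0:=\Psi(0,\cdot)$ satisfies \ainc{p} and \adec{q} and generates a scale. Set $\sigma:=\nu2^{-N-2}$, and let $G$ be a Borel function with
\begin{gather}
\nu\Psi(x,\eta)\le G(x,t,\eta)\le\Psi(x,\eta)+\sigma,\label{eq:G1}\\
\frac{G(0,t,\eta)}{1+\delta}\le G(x,t,\eta)\le(1+\delta)\,G(0,t,\eta)
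\quad\text{when }\Psi_0(\eta)\le\tfrac1\delta .\label{eq:G2}
\end{gather}
Then every $(1+\delta)$-quasiminimizer $u$ of $\int G(x,u,\nabla u)\,dx$ in $B_{2N}$ with $0\le u\le1$ belongs to $\DG_N$.
\end{lem}

\begin{proof}
As before, it suffices to consider $w=u$. We will choose a large integer $J$, and then $\delta$ so small that $Lc_n^q2^{N+J}\le\frac1\delta$. In this proof $c$ depends only on $n$, $p$, $q$ and $L$.

Let $-N\le j\le N+J$. If $\Psi_0(\eta)=2^j$, then \eqref{eq:G1} and \eqref{eq:G2} give $\Psi(x,\eta)\ge\frac\nu22^j-\sigma\ge\frac\nu42^j$. By the convexity of $\Psi(x,\cdot)$ and \eqref{eq:G1},
\begin{equation}\label{eq:coercive}
2^j\|\eta\|_j\le4\nu^{-2}\,G(x,t,\eta)\qquad\text{when }\|\eta\|_j\ge1 .
\end{equation}
Fix $-N\le k\le l\le N$ and a $k$-admissible $\phi$ with support in $B_N$, and let $U:=\{\phi>0\}$. We have $G(0,\phi,\nabla\phi)\le2^{k+1}$ and $G(x,\phi,\nabla\phi)\le2^{k+2}$ a.e. Comparing $w$ with $\max\{w,\phi\}$ and using \eqref{eq:coercive} with $j=k$, we obtain \eqref{eq:C1} with constant $2+32\nu^{-2}$.

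Let $\mathcal A$ be the set of Lipschitz functions $\psi$ with $0\le\psi\le\phi$ and $\Psi_0(\nabla\psi)\le\frac1\delta$ a.e., and let $\cE(\psi):=\int_UG(0,\psi,\nabla\psi)\,dx$. Take $\psi\in\mathcal A$ and $h\in B_N$, and set $f:=\min\{\psi,w_h\}$, extended by zero outside $B_N$. The proof of \eqref{eq:lattice}, followed by \eqref{eq:G2}, gives
\begin{equation}\label{eq:fenergy}
\int_UG(x+h,f,\nabla f)\,dx\le(1+\delta)\int_UG(x+h,\psi,\nabla\psi)\,dx\le(1+\delta)^2\cE(\psi).
\end{equation}

For $N<j\le N+J$, let $g_j$ be the function from \eqref{eq:trunc} for $f$ and the norm $\|\cdot\|_j$, and let $O_j:=\{g_j\ne f\}$. If $i$ is the largest index in this range with $\|\eta\|_i>1$, then Lemma~\ref{lem:gauge}(a), $p>1$ and \eqref{eq:coercive} imply that
\[
\sum_{N<j\le i}2^j\|\eta\|_j\le L^{\frac1p}\sum_{j\le i}2^{j+\frac{i-j}p}\|\eta\|_i\le c\,2^i\|\eta\|_i\le c\,G(x+h,t,\eta).
\]
We use this with $\eta=\nabla f(x)$ and $t=f(x)$. By \eqref{eq:trunc} and \eqref{eq:fenergy}, $\sum_j2^j|O_j|\le c\,\cE(\psi)$. So we can fix $j$ such that
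\[
2^j|O_j|\le\tfrac cJ\,\cE(\psi).
\]

Define $\hat\psi:=\min\{(g_j)_+,\phi\}$. Then $\hat\psi=f$ outside $O_j$, and $\|\nabla\hat\psi\|_j\le c_n$. By \adec{q}, $\Psi_0(\nabla\hat\psi)\le Lc_n^q2^j\le\frac1\delta$, and so $\hat\psi\in\mathcal A$. We use \eqref{eq:G2} and \eqref{eq:fenergy} in $U\setminus O_j$, and \eqref{eq:G1} in $O_j$, to find that
\[
\cE(\hat\psi)\le\Big((1+\delta)^3+\frac cJ\Big)\cE(\psi)
\quad\text{and}\quad
\int|\hat\psi-f|\,dx\le\frac cJ\,\cE(\psi)\sup\phi .
\]
Both $\cE(\phi)$ and $\sup\phi$ are bounded in terms of $n$ and $N$. We choose $J$ large and then $\delta$ small so that $((1+\delta)^3+\frac cJ)^N\le2$, and so that the last bound is at most $N^{-2}$ whenever $\cE(\psi)\le2\cE(\phi)$.

Starting from $\phi\in\mathcal A$, we apply this construction with $h=h_1,\dots,h_m$ in turn. Taking the minimum with a fixed function does not increase $L^1$-distances. So the resulting $\psi\in\mathcal A$ is within $mN^{-2}\le\frac1N$ of $\min\{\phi,w_{h_1},\dots,w_{h_m}\}$ in $L^1(B_N)$. Moreover,
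\[
\nu\int\Psi_0(\nabla\psi)\,dx\le\cE(\psi)\le2\cE(\phi)\le2^{k+2}|U| .
\]
Since $(\|\eta\|_l-1)_+^p\le L2^{-l}\Psi_0(\eta)$ by Lemma~\ref{lem:gauge}(b), \eqref{eq:C2} holds with constant $4L/\nu$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nonaut}]
Take $C_0$ from Lemma~\ref{lem:cacc2}, then $N$ from Theorem~\ref{thm:decay}, and then $\delta$ and $\sigma$ from Lemma~\ref{lem:cacc2}. Set $Q_1:=1+\delta$. We may assume that $\osc(u,\Omega)\le\lambda_0$ for some $\lambda_0\in(0,\infty)$. Let $x_0\in\Omega'\Subset\Omega$, and define $D_E$ and $T$ by means of $\Phi(x_0,\cdot)$. By \azero{} and Lemma~\ref{lem:gauge}(a),
\begin{equation}\label{eq:uniform}
B_{(L^2E)^{-1/p}}\subset D_E\subset\overline{B_{(L^2/E)^{1/q}}}\qquad\text{for }E\ge L .
\end{equation}
We use \vaone{} with $\epsilon:=\min\{\frac{\nu\delta}4,\frac\delta{\kappa\lambda_0}\}$. Choose $E_0\ge\max\{L,\frac{4\Lambda}\sigma,\frac{16\Lambda_\epsilon}{\sigma\delta}\}$ so large that $\kappa\lambda_0D_{E_0}$ lies in the ball centered at the origin with radius $\min\{r_\epsilon,\dist(\Omega',\partial\Omega)\}$. By \eqref{eq:uniform}, $E_0$ can be taken independent of $x_0$.

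We show that \eqref{eq:step} holds for $E\ge E_0$ and $\lambda\le\lambda_0$. Let $\tilde u$ be as in \eqref{eq:rescale}, but add the constant $\frac\sigma2$ to $G$. This preserves the quasiminimizing property. With $\Psi(x,\eta):=\Phi(x_0+\lambda Tx,T^{-\top}\eta)/E$, we obtain from \eqref{eq:growth} that
\[
\nu\Psi(x,\eta)+\tfrac\sigma4\le G(x,t,\eta)\le\Psi(x,\eta)+\sigma ,
\]
which implies \eqref{eq:G1}.

To check \eqref{eq:G2}, let $\rho$ satisfy $\Phi^+(x_0,\rho)=E$. Then $D_E\subset\overline{B_{1/\rho}}$. Hence every $y\in x_0+\kappa\lambda D_E$ satisfies $\epsilon|y-x_0|\le\delta/\rho$. For $y\ne x_0$, convexity gives
\[
\Phi^+\Big(x_0,\frac1{\epsilon|y-x_0|}\Big)\ge\Phi^+\Big(x_0,\frac\rho\delta\Big)\ge\frac E\delta .
\]
So \vaone{} applies whenever $\Psi_0(\eta)\le\frac1\delta$, and
\[
|G(x,t,\eta)-G(0,t,\eta)|\le\epsilon\Psi_0(\eta)+\frac{\Lambda_\epsilon}E
\le\Big(\frac\epsilon\nu+\frac{4\Lambda_\epsilon}{\sigma E}\Big)G(0,t,\eta)\le\frac\delta2\,G(0,t,\eta).
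\]
Thus \eqref{eq:G2} holds. By Lemma~\ref{lem:cacc2}, $\tilde u\in\DG_N$, and \eqref{eq:step} follows.

As in the proof of Theorem~\ref{thm:main}, we now obtain \eqref{eq:iterate} with $E_i=M^iE_0$ and $M=L(\kappa N)^q$. By \eqref{eq:uniform}, the set in \eqref{eq:iterate} contains the ball $B_{c(\gamma/M)^i}(x_0)$, with $c$ independent of $i$ and $x_0$. Hence $u\in C^{0,\alpha}_\loc(\Omega)$ with $\alpha=\log\gamma/\log(\gamma/M)$.
\end{proof}

\end{document}
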